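# Centralisers of non-linearisable rational germs and trigonometric circle maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Avila, Cheraghi and Eliad proved that the germ $e^{2\pi i\alpha}z+z^2$ has trivial analytic centraliser for a dense set of irrational $\alpha$. We prove that the centraliser is trivial if and only if $\alpha$ is not a Brjuno number. More generally, at any Cremer or parabolic cycle of a rational map, the iterates of the return map have finite index in its local centraliser. The index is at most the number of grand orbits of non-preperiodic critical points. We also determine the centraliser of every non-linearisable circle diffeomorphism given by a trigonometric polynomial. In particular, every diffeomorphism in the Arnold family is either analytically linearisable or has trivial centraliser.

## 1. Introduction

We write $f^n$ for the $n$-th iterate of $f$. If $h$ is a germ of biholomorphism fixing a point $p$, then $\operatorname{Cent}(h)$ is the group of germs of biholomorphisms that fix $p$ and commute with $h$. Circle diffeomorphisms are always real-analytic and orientation preserving, and their centralisers are taken in this class. The centraliser is *trivial* if it equals $\langle h\rangle=\{h^k:k\in\mathbb Z\}$.

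*Linearisable* means analytically conjugate to a linear map or, on the circle, to a rotation. A linearisable map has uncountable centraliser. For a rational map of degree at least two, the non-linearisable indifferent periodic points are the Cremer points and the parabolic points.

### Previous results

Put
$$Q_\alpha(z)=e^{2\pi i\alpha}z+z^2,\qquad S_{a,b}(x)=x+a+b\sin 2\pi x\quad\Big(0<b<\frac1{2\pi}\Big).$$
An irrational $\alpha$ is a *Brjuno number* if the denominators of its convergents satisfy $\sum q_n^{-1}\log q_{n+1}<\infty$. Rational numbers are not Brjuno. By Brjuno [Br] and Yoccoz [Yo], $Q_\alpha$ is linearisable at $0$ exactly when $\alpha$ is Brjuno. Geyer [Ge] showed that a linearisable $S_{a,b}$ has Brjuno rotation number.

Non-linearisability alone does not make a centraliser small. Pérez-Marco [PM] constructed non-linearisable germs and circle diffeomorphisms with irrational rotation number and uncountable centraliser. In the other direction, Avila, Cheraghi and Eliad [ACE] proved the following.

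* $\operatorname{Cent}(Q_\alpha)$ is trivial for all rational $\alpha$ and for a dense set of irrational $\alpha$.
* $\operatorname{Cent}(S_{a,b})$ is trivial when $S_{a,b}$ has a parabolic cycle. For each $b$, it is also trivial for some parameters $a$ realising a dense set of irrational rotation numbers.

Their irrational parameters are produced by successive perturbation and are not explicit. To my knowledge, these are the best previous results on trivial centralisers at irrational rotation numbers in either setting.

### New results

**Theorem A.** *For $\alpha\in\mathbb R$, the centraliser of $Q_\alpha$ at $0$ is trivial if and only if $\alpha$ is not a Brjuno number.*

This follows from a bound for all rational maps. Two points $z,w$ lie in the same *grand orbit* of $f$ if $f^a(z)=f^b(w)$ for some $a,b\ge0$. Let $m(f)$ be the number of grand orbits that contain a critical point with infinite forward orbit.

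**Theorem B.** *Let $f$ be a rational map of degree $d\ge2$. Let $p$ be a Cremer or parabolic point of exact period $n$, and let $h$ be the germ of $f^n$ at $p$. Then*
$$[\operatorname{Cent}(h):\langle h\rangle]\le m(f).$$
*In particular, the index is at most $2d-2$, and at most $d-1$ if $f$ is a polynomial. If $f(z)=z^d+c$, the centraliser is trivial.*

The bound $d-1$ is attained whenever $\lambda z+z^d$, with $|\lambda|=1$, is non-linearisable at $0$. Indeed, the rotations by $(d-1)$-th roots of unity commute with this germ $h$, and they lie in distinct cosets of the torsion-free group $\langle h\rangle$.

Dudko, Luo and Zhang [DLZ], using [BCR], have recently shown that the Brjuno condition is necessary for linearisability for all polynomials. Together with their result, Theorem B gives a dichotomy at every indifferent cycle of a polynomial of degree at least two: the centraliser is isomorphic to $\mathbb C^*$ if the rotation number is Brjuno, and is virtually cyclic otherwise. Our proofs do not use [DLZ].

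The method also describes the local conjugacies themselves.

**Theorem C.**

1. *Let $f_1,f_2$ be rational maps of degree at least two. Let $g$ be a germ of biholomorphism at a Cremer or parabolic fixed point of $f_1$, with $g\circ f_1=f_2\circ g$. Then there are non-constant rational maps $E,\varphi_1,\varphi_2$ such that $\varphi_i\circ E=f_i\circ\varphi_i$ and $g=\varphi_2\circ\varphi_1^{-1}$ for a local branch of $\varphi_1^{-1}$. In particular, $g$ is algebraic and $\deg f_1=\deg f_2$.*
2. *If moreover $f_1=f_2$ is a polynomial, then $g$ or $g^{-1}$ is a polynomial.*
3. *The centraliser of an entire function at a non-linearisable indifferent fixed point is countable.*

Thus Pérez-Marco's germs are not analytically conjugate to germs of rational or entire maps.

For the circle $\mathbb T=\mathbb R/\mathbb Z$, let $\mathcal T$ be the set of diffeomorphisms $x\mapsto x+P(x)$, where $P$ is a non-constant real trigonometric polynomial on $\mathbb T$ with $1+P'>0$.

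**Theorem D.** *Let $f_1,f_2\in\mathcal T$, with $f_1$ not linearisable. Every analytic circle diffeomorphism $g$ with $g\circ f_1=f_2\circ g$ has the form $g=R\circ f_1^k$, where $k\in\mathbb Z$ and $R$ is a rotation conjugating $f_1$ to $f_2$.*

*In particular, if $f(x)=x+P(x)$ belongs to $\mathcal T$ and is not linearisable, and $1/\ell$ is the least period of $P$, then*
$$\operatorname{Cent}(f)=\langle f\rangle\times\langle x\mapsto x+1/\ell\rangle .$$
*Hence $\operatorname{Cent}(S_{a,b})$ is trivial if and only if $S_{a,b}$ is not linearisable.*

By [Ge], this covers every $S_{a,b}$ whose rotation number is not Brjuno.

### Method and related work

We continue the graph of a local symmetry to a Riemann surface $S$ carrying a holomorphic self-map. This construction is due to Inou [In], who applied it to conjugacies between polynomial-like restrictions. Ji and Xie [JX, §2] extended his result to non-injective restrictions with a repelling fixed point, and our use of Eremenko's theorem follows theirs.

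Our starting point is that non-linearisability already prevents $S$ from being hyperbolic. We obtain Theorem B by continuing several symmetries at once and following a single critical orbit. For Theorem D the maps are transcendental, and we combine growth estimates with a descent modelled on Pakovich's treatment of rational semiconjugacies [Pa].

Parabolic germs can also be studied through their horn maps, and local-to-global results for them appear in [LM, IM, Mo]. We include them because the proof is the same. The main new content of Theorems B and C is the Cremer case.

## 2. Continuing local conjugacies

Let $X=X_1\times\dots\times X_k$ be a product of Riemann surfaces. A holomorphic map from a connected Riemann surface to $X$, or a germ of such a map, is *admissible* if none of its coordinates is constant. A *branch* is an irreducible germ of analytic curve, at some point of $X$, on which no coordinate is constant.

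We use the following standard facts about local normalisation of curves (see [Ch]).

* Every branch has an injective holomorphic parametrisation $\gamma:(\mathbb C,0)\to X$, unique up to a biholomorphic change of parameter.
* The image of an admissible germ $u$ is a branch. If $\gamma$ parametrises this branch injectively, then $u=\gamma\circ\sigma$ with $\sigma$ holomorphic.
* Distinct branches at the same point have representatives that meet only at that point.

Let $\mathcal B$ be the set of all branches, and let $\iota:\mathcal B\to X$ send a branch to its base point. For each injective admissible map $\gamma$ on a disc, take
$$t\longmapsto\text{the image of the germ of }\gamma\text{ at }t$$
as a local parametrisation of $\mathcal B$. The first two facts show that these charts are holomorphically compatible. The third shows that $\mathcal B$ is Hausdorff. So each component of $\mathcal B$ is a Riemann surface, on which $\iota$ is admissible. We have the following lifting property.

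**(L)** *Every admissible map $u:W\to X$ has a unique holomorphic lift $\hat u:W\to\mathcal B$ with $\iota\circ\hat u=u$.*

Indeed, let $\hat u(w)$ be the image of the germ of $u$ at $w$. This map is holomorphic by the second fact. Conversely, any holomorphic lift is non-constant, hence open, so its value at $w$ must be that image.

**Proposition 2.1** (cf. [In]). *Let $f_i:X_i\to X_i$ be non-constant holomorphic maps. Let $W$ be a connected Riemann surface, $W'\subset W$ a non-empty domain, and $h:W'\to W$ holomorphic. Suppose that $u_i:W\to X_i$ are injective holomorphic maps with $u_i\circ h=f_i\circ u_i$ on $W'$.*

*Then there are a connected Riemann surface $S$ containing $W$ as an open subset, a holomorphic map $E:S\to S$ extending $h$, and holomorphic maps $\varphi_i:S\to X_i$ extending $u_i$, such that*
$$\varphi_i\circ E=f_i\circ\varphi_i\qquad(1\le i\le k).$$
*If all the $f_i$ are rational maps of $\hat{\mathbb C}$, then $E$ has finite fibres.*

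*Proof.* Put $u=(u_1,\dots,u_k)$ and $F=f_1\times\dots\times f_k$. The lift $\hat u$ is injective, so it is an open embedding. Let $S$ be the component of $\mathcal B$ containing $\hat u(W)$, and let $\varphi_i$ be the coordinates of $\iota|_S$.

The map $F\circ\iota|_S$ is admissible. Let $E:S\to\mathcal B$ be its lift. On $W'$, both $E\circ\hat u$ and $\hat u\circ h$ lift $F\circ u$, so they agree. Hence the connected set $E(S)$ meets $S$, and $E(S)\subset S$. Identifying $W$ with $\hat u(W)$ gives the first assertion.

If the $f_i$ are rational, then $F$ is a finite map. The preimage under $F$ of a branch $s$ is then a union of finitely many irreducible curve germs, based at the finitely many points of $F^{-1}(\iota(s))$. Every element of $E^{-1}(s)$ is one of these germs. ∎

By uniformisation, a Riemann surface that is not hyperbolic is isomorphic to $\hat{\mathbb C}$, $\mathbb C$, $\mathbb C^*$ or a torus.

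## 3. Germs

**Lemma 3.1.** *In Proposition 2.1, suppose that $h$ has a non-linearisable indifferent fixed point $p$. Then $S$ is not hyperbolic. If the $f_i$ are rational of degree at least two, then either $S\cong\hat{\mathbb C}$ and $E$ is rational, or $S\cong\mathbb C$ and $E$ is a polynomial. In both cases $\deg E\ge2$.*

*Proof.* Lift $E$ to a self-map $\tilde E$ of the universal cover of $S$ that fixes a point over $p$. The germ of $\tilde E$ at this point is conjugate to $h$. If the cover were the disc, with the fixed point at $0$, the Schwarz lemma would make $\tilde E$ a rotation. So $S$ is not hyperbolic. Likewise, $\tilde E$ is not an affine map of $\mathbb C$.

Now let the $f_i$ be rational, so that $E$ has finite fibres. Every holomorphic self-map of a torus has an affine lift. By Picard's theorem, a holomorphic self-map of $\mathbb C^*$ with finite fibres has the form $cz^j$, and this also has an affine lift. These two cases are therefore excluded.

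If $S\cong\mathbb C$, then $E$ is a polynomial by Picard's theorem, and it is not affine. If $S\cong\hat{\mathbb C}$, then $E$ and $\varphi_1$ are rational, and $\varphi_1\circ E=f_1\circ\varphi_1$ gives $\deg E=\deg f_1$. ∎

We need two classical facts about a rational map $E$ of degree at least two with a Cremer or parabolic fixed point $p$ (see [Mi, §§4, 10, 11, 14]).

**(F1)** Some critical orbit of $E$ has infinitely many distinct points in every neighbourhood of $p$.

**(F2)** The point $p$ lies in the Julia set. Hence every non-periodic point has an iterated preimage in every neighbourhood of $p$.

### Proof of Theorem B

Put $m=m(f)$ and take any $g_0,\dots,g_m\in\operatorname{Cent}(h)$. We show that two of them lie in the same coset of $\langle h\rangle$.

Choose a disc $W$ around $p$ on which all the $g_i$ are defined and injective. Apply Proposition 2.1 with $m+1$ factors, taking $u_i=g_i$ and $f_i=f^n$. We obtain $S\supset W$ and maps $E,\varphi_i$ with
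$$\varphi_i|_W=g_i,\qquad \varphi_i\circ E=f^n\circ\varphi_i. \tag{3.1}$$
By Lemma 3.1, $E$ is a rational map or a polynomial of degree at least two, and $p$ is a Cremer or parabolic fixed point of $E$.

Let $c$ be a critical point given by (F1). It is not periodic, so it lies in $S$ even when $S\cong\mathbb C$. By (F2), there are $x\in W$ and $r\ge0$ with $E^r(x)=c$. The orbit $O=\{E^t(x):t\ge0\}$ has infinitely many points in every neighbourhood of $p$.

We claim that each $\varphi_i(x)$ lies in one of the $m$ grand orbits counted by $m(f)$. The map
$$\varphi_i\circ E^{r+1}=f^{n(r+1)}\circ\varphi_i$$
has a critical point at $x$, whereas $\varphi_i$ is injective near $x$. So the forward $f$-orbit of $\varphi_i(x)$ contains a critical point of $f$. This orbit also contains $\varphi_i(O\cap W)$, which is infinite because $\varphi_i$ is injective on $W$. This proves the claim.

By the pigeonhole principle, there are $i\ne j$ and $a,b\ge0$ with
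$$f^a(\varphi_i(x))=f^b(\varphi_j(x)).$$
Applying $f^{nt}$ for each $t\ge0$ and using (3.1), we see that $f^a\circ\varphi_i$ and $f^b\circ\varphi_j$ agree on $O$. Since $O$ accumulates at $p$, the identity theorem gives
$$f^a\circ g_i=f^b\circ g_j\quad\text{near }p.$$
Evaluating at $p$ gives $a\equiv b\pmod n$. After composing both sides with an iterate of $f$, we may assume that $n$ divides $a$ and $b$. Then $h^{a/n}\circ g_i=h^{b/n}\circ g_j$, as required.

Finally, $f$ has at most $2d-2$ critical points. A polynomial fixes $\infty$ and has at most $d-1$ other critical points, and $z^d+c$ has only one. ∎

### Proof of Theorem A

If $\alpha$ is Brjuno, then $Q_\alpha$ is linearisable [Br], so its centraliser is uncountable. Otherwise $0$ is a parabolic point or, by [Yo], a Cremer point. Since $m(Q_\alpha)\le1$, Theorem B shows that the centraliser is trivial. ∎

### Proof of Theorem C

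In each part, apply Proposition 2.1 with $h=f_1$, $u_1=\mathrm{id}$ and $u_2=g$, where $W$ is a small round disc centred at the fixed point $p$.

(1) On $W$ we have $g=\varphi_2\circ\varphi_1^{-1}$. By Lemma 3.1, it remains to show that the $\varphi_i$ are rational when $S\cong\mathbb C$. We use the following theorem of Eremenko [Er, Theorem 2]; see also [BE] and [JX, §2].

> If $E$ and $f$ are rational maps with $\deg E\ge2$, and $\varphi\circ E=f\circ\varphi$ for a transcendental meromorphic function $\varphi$ on $\mathbb C$, then $f$ is a Lattès map.

Each $f_i$ has an indifferent fixed point, so it is not Lattès. Hence each $\varphi_i$ is rational, and $\deg f_1=\deg E=\deg f_2$.

(2) Write $f=f_1=f_2$. The image of $(\varphi_1,\varphi_2)$ is an irreducible algebraic curve that is invariant under $f\times f$ and contains the graph of $g$. Since $f$ has an indifferent fixed point, it is not conjugate to a power map or to plus or minus a Chebyshev polynomial.

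For such $f$, Medvedev and Scanlon [MS, Theorem 6.24] show that every irreducible $(f\times f)$-invariant curve in $\mathbb C^2$, other than a horizontal or vertical line, has the form $w=q(z)$ or $z=q(w)$ with $q$ a polynomial. Thus $g=q$ or $g^{-1}=q$.

(3) Take $X_1=X_2=\mathbb C$ and $f_1=f_2=f$. The surface $S$ is not hyperbolic by Lemma 3.1. It is not compact, because $\varphi_1:S\to\mathbb C$ is non-constant. So it is $\mathbb C$ or $\mathbb C^*$.

As $p$ is non-linearisable, $E$ is not an automorphism and $p$ lies in its Julia set. This set is perfect, and repelling periodic points are dense in it [Ba, Bo, Mi]. We now follow Baker's argument for commuting entire functions [Ba].

Choose a repelling periodic point $x\in W$ of $E$, of period $N$. The maps $\varphi_1=\mathrm{id}$ and $\varphi_2=g$ conjugate the germ of $E^N$ at $x$ to the germs of $f^N$ at $x$ and at $g(x)$. So $x$ and $g(x)$ are repelling fixed points of $f^N$. In the Koenigs coordinates at these two points, normalised to have derivative one, $g$ has the form $\zeta\mapsto t\zeta$.

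Choose another periodic point $x'$ of $E$ sufficiently close to $x$. Then $t$ is the ratio of the Koenigs coordinates of $g(x')$ and $x'$, both of which are periodic under $f$. Since $f$ has countably many periodic points, there are countably many possibilities for $(x,g(x),N,t)$. These data determine $g$ near $x$, and hence on any disc centred at $p$ that contains $x$ and on which $g$ is holomorphic. ∎

## 4. Circle maps

Let $\mathcal C=\mathbb C/\mathbb Z\supset\mathbb T$. Let $\mathcal E$ be the semigroup of holomorphic maps $\mathcal C\to\mathcal C$ that restrict to orientation-preserving diffeomorphisms of $\mathbb T$. Each $u\in\mathcal E$ has an entire lift
$$u(z)=z+\sum_{j\in\mathbb Z}c_je^{2\pi ijz},\qquad c_{-j}=\overline{c_j}. \tag{4.1}$$
It is a rotation exactly when $c_j=0$ for all $j\ne0$.

We have $\mathcal T\subset\mathcal E$. For $f\in\mathcal T$, the derivative $f'$ is a Laurent polynomial in $e^{2\pi iz}$ with terms of both positive and negative degree. So the critical set of $f$ in $\mathcal C$ is finite and non-empty.

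### 4.1. Reduction to global semiconjugacies

**Lemma 4.1.** *Let $E$ be a holomorphic self-map of a hyperbolic Riemann surface. Suppose that $E$ restricts to an orientation-preserving diffeomorphism of an analytic Jordan curve $\Gamma$. Then $E|_\Gamma$ is linearisable.*

*Proof.* By the Schwarz–Pick lemma, the derivative of $E|_\Gamma$ with respect to hyperbolic arclength is at most $1$. Its mean is $1$, because $E|_\Gamma$ is a diffeomorphism. So it is identically $1$. Normalised arclength is therefore an analytic coordinate in which $E|_\Gamma$ is a rotation. ∎

**Lemma 4.2.** *Let $u_1,u_2$ be circle diffeomorphisms, and extend $u=(u_1,u_2)$ holomorphically to a connected neighbourhood of $\mathbb T$, with values in $X=\mathcal C^2$. Suppose that the component $S$ of $\mathcal B$ containing the image of $\hat u$ is not hyperbolic.*

*Then $S$ can be identified with $\mathcal C$ so that $\hat u$ restricts to an orientation-preserving diffeomorphism of $\mathbb T$. Both coordinates of $\iota|_S$ then belong to $\mathcal E$.*

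*Proof.* Since $u_1$ is a diffeomorphism, $\hat u$ embeds $\mathbb T$ as an analytic Jordan curve $\Gamma$. The first coordinate $S\to\mathcal C$ is non-constant and sends $\Gamma$ to a non-contractible loop. So $S$ is neither compact nor simply connected, and $S\cong\mathbb C^*$.

Complex conjugation on $\mathcal C^2$ induces an antiholomorphic involution of $\mathcal B$. It fixes $\Gamma$ pointwise, so it preserves $S$. An antiholomorphic automorphism of $\mathbb C^*$ has the form $w\mapsto c\bar w$ or $w\mapsto c/\bar w$. Only the second form, with $c>0$, can fix a Jordan curve pointwise.

After rescaling, $\Gamma$ is therefore the unit circle. We adjust its orientation by $w\mapsto1/w$ if necessary, and put $w=e^{2\pi iz}$. On $\mathbb T$, the coordinates of $\iota$ are then $u_i\circ\hat u^{-1}$. ∎

The main step is the following statement, proved in §4.3.

**Proposition 4.3.** *Let $f\in\mathcal T$ be non-linearisable. Suppose that $E,\varphi\in\mathcal E$ satisfy $\varphi\circ E=f\circ\varphi$. Then $\varphi=f^k\circ R$ for some $k\ge0$ and some rotation $R$.*

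*Proof of Theorem D from Proposition 4.3.* Apply Proposition 2.1 with $X_i=\mathcal C$, $h=f_1$, $u_1=\mathrm{id}$ and $u_2=g$, where $W$ is a thin annulus around $\mathbb T$. By Lemma 4.1, $S$ is not hyperbolic. Lemma 4.2 then gives $E,\varphi_1,\varphi_2\in\mathcal E$ with $\varphi_i\circ E=f_i\circ\varphi_i$, and with $g=\varphi_2\circ\varphi_1^{-1}$ on $\mathbb T$.

Both $f_i$ are non-linearisable, so $\varphi_i=f_i^{k_i}\circ R_i$ with $R_i$ a rotation. On $\mathbb T$ we obtain
$$R:=R_2\circ R_1^{-1}=f_2^{-k_2}\circ g\circ f_1^{k_1}=g\circ f_1^{k_1-k_2}.$$
Thus $g=R\circ f_1^{k_2-k_1}$, and $R$ conjugates $f_1$ to $f_2$.

The rotation by $t$ commutes with $f(x)=x+P(x)$ exactly when $P(x+t)-P(x)$ is an integer constant. This constant has mean zero, so the condition says that $t$ is a period of $P$. Finally, $f$ has infinite order because it has a critical point in $\mathcal C$. So $\langle f\rangle$ meets this finite group of rotations trivially. ∎

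### 4.2. Growth estimates

For $y>0$ and $u\in\mathcal E$, put
$$A_y=\{z\in\mathcal C:|\operatorname{Im}z|\le y\},\qquad M_u(y)=\max_{A_y}|\operatorname{Im}u|.$$
The function $M_u$ is non-decreasing. By the maximum principle and symmetry, the maximum is attained on the circle $\operatorname{Im}z=y$. The mean of $\operatorname{Im}u$ on this circle is $y$, so $M_u(y)\ge y$.

Below, the constants $C\ge1$ and the meaning of "large $y$" may depend on the maps involved. We write $\exp^j$ for the $j$-th iterate of $\exp$.

**Lemma 4.4.** *Suppose that $u\in\mathcal E$ is not a rotation. For large $y$:*

*(a) $M_u(y)\ge e^{2y}$;*

*(b) $u$ has at most $\log M_u(y+2)$ critical points in $A_y$.*

*Proof.* By (4.1), for $j\ne0$ the $j$-th Fourier coefficient of $x\mapsto\operatorname{Im}u(x+iy)$ is $ic_j\sinh(2\pi jy)$. Hence
$$|c_j|\sinh(2\pi|j|y)\le M_u(y).$$
This gives (a). Using the same inequality at height $y+1$ and differentiating (4.1), we also get $|u'|\le CM_u(y+1)$ on $A_y$.

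Let $Z(t)$ be the number of zeros of $u'$ in $A_t$, counted with multiplicity, and put $I(t)=\int_0^1\log|u'(x+it)|\,dx$. The function $I$ is even, and $u'$ has no real zeros. Jensen's formula for an annulus therefore gives $I(t)-I(0)=\pi\int_0^tZ(s)\,ds$. Thus
$$\pi Z(y)\le I(y+1)-I(0)\le\log M_u(y+2)+C,$$
which gives (b). ∎

**Lemma 4.5.** *There is an absolute constant $C_0$ such that, for all $u\in\mathcal E$, $w\in\mathcal C$ and $y\ge1$,*
$$M_u(y)\le C_0\big(N+y+|\operatorname{Im}w|\big),\qquad\text{where }N=\#\big(u^{-1}(w)\cap A_{y+1}\big).$$

*Proof.* We work with the lift (4.1). Choose $z_0\in\mathbb C$ with $\operatorname{Im}z_0=\operatorname{Im}u(z_0)=y$. Choose the lift of $w$ so that $|\operatorname{Re}(w-u(z_0))|\le1$. Put
$$K=\big\lceil 2N+y+|\operatorname{Im}w|+1\big\rceil .$$
Then $|u(z_0)-w|\le K$.

The disc $D=\{|z-z_0|<1\}$ projects into $A_{y+1}$ at most two-to-one. So $u(D)$ contains at most $2N$ points of $w+\mathbb Z$. It therefore omits two points $w_1=w+j_1$ and $w_2=w+j_2$, with integers $0\le j_1\le K$ and $2K\le j_2\le3K$.

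The function $v=(u-w_1)/(w_2-w_1)$ omits $0$ and $1$ on $D$, and $|v(z_0)|\le2$. By Schottky's theorem, $|v|\le C_1$ on $\{|z-z_0|\le1/2\}$, with $C_1$ absolute. This disc contains a full period of the line $\operatorname{Im}z=y$. Hence $M_u(y)\le|\operatorname{Im}w|+3KC_1$, which proves the lemma. ∎

Put $\kappa=1/(2C_0)$. Part (b) below is a version for the cylinder of Pólya's classical lower bound for the growth of a composition.

**Corollary 4.6.** *Let $u,v\in\mathcal E$, where $v$ is not a rotation.*

*(a) Every fibre of $v$ is infinite.*

*(b) For large $y$, we have $M_{u\circ v}(y+1)\ge M_u(\kappa M_v(y))$ and $M_{u\circ v}(y)\ge M_u(e^y)$.*

*(c) If $u$ is a composition of $j\ge1$ non-rotations in $\mathcal E$, then $M_u(y)\ge\exp^j(y)$ for large $y$.*

*Proof.* A finite fibre would give $M_v(y)=O(y)$ by Lemma 4.5, contradicting Lemma 4.4(a). This proves (a).

Suppose that $v(A_{y+1})$ omits a point $w$ with $|\operatorname{Im}w|\le\kappa M_v(y)$. Lemma 4.5 gives $M_v(y)\le C_0y+M_v(y)/2$, which fails for large $y$. So $v(A_{y+1})\supset A_{\kappa M_v(y)}$ for large $y$. This gives the first inequality in (b). The second follows because $\kappa M_v(y-1)\ge e^y$ for large $y$.

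Part (c) follows by induction from (b) and Lemma 4.4(a). ∎

### 4.3. Proof of Proposition 4.3

Fix a non-linearisable $f\in\mathcal T$. Call $(E,\varphi)\in\mathcal E^2$ a *solution* if $\varphi\circ E=f\circ\varphi$. For any solution, $E|_{\mathbb T}$ is analytically conjugate to $f$, so it is not linearisable. In particular, $E$ is not a rotation.

Since $f\in\mathcal T$, we have $M_f(y)\le e^{Cy}$ for $y\ge1$. Therefore every solution satisfies
$$M_{\varphi\circ E}(y)=M_{f\circ\varphi}(y)\le\exp(CM_\varphi(y))\qquad(y\ge1). \tag{4.2}$$

**Lemma 4.7.** *For every solution $(E,\varphi)$ there is $k\ge1$ such that $M_\varphi(y)\le\exp^k(y)$ for large $y$.*

*Proof.* By Corollary 4.6(b) and (4.2), we have $M_\varphi(e^y)\le\exp(CM_\varphi(y))$ for large $y$. Put $T=2CM_\varphi$. There is then $y_0$ such that
$$T(e^y)\le2Ce^{T(y)/2}\le e^{T(y)}\qquad(y\ge y_0).$$
Choose $k$ so that $T(y)\le\exp^k(y)$ on $[y_0,e^{y_0}]$. The displayed inequality carries this bound from $y$ to $e^y$. So the bound holds for all $y\ge y_0$. ∎

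**Lemma 4.8.** *Let $(E,\varphi)$ be a solution. If the map $(E,\varphi):\mathcal C\to\mathcal C^2$ has finite fibres, then $\varphi$ is a rotation.*

*Proof.* **Step 1: $\varphi$ has no critical points.** Suppose that $\varphi'(s)=0$. The set $E^{-1}(s)$ is infinite by Corollary 4.6(a). By hypothesis, its image under $\varphi$ is an infinite subset of $f^{-1}(\varphi(s))$.

Let
$$V=\{f^j(c):f'(c)=0,\ j\ge0\}.$$
This is a finite union of forward orbits. An infinite forward orbit meets each fibre of $f$ at most once, so $V$ meets each fibre of $f$ in a finite set. We may therefore choose $x\in E^{-1}(s)$ with $\varphi(x)\notin V$.

Put $\Lambda=\bigcup_{j\ge0}E^{-j}(x)$, and take $z\in E^{-j}(x)$. Since $f^j(\varphi(z))=\varphi(x)\notin V$, the point $\varphi(z)$ is not critical for $f^{j+1}$. On the other hand,
$$f^{j+1}\circ\varphi=\varphi\circ E^{j+1}$$
has a critical point at $z$, because $E^{j+1}(z)=s$. Hence $\varphi'(z)=0$.

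Thus $\Lambda$ consists of zeros of $\varphi'$. It is a non-empty closed discrete set disjoint from $\mathbb T$, and $E^{-1}(\Lambda)\subset\Lambda$. So $\mathcal C\setminus\Lambda$ is a hyperbolic surface that contains $\mathbb T$ and is mapped into itself by $E$. By Lemma 4.1, $E|_{\mathbb T}$ is linearisable, a contradiction.

**Step 2: $\varphi$ is a rotation.** Suppose not, and let $c$ be a critical point of $f$. By Step 1 and the identity
$$(\varphi'\circ E)\,E'=(f'\circ\varphi)\,\varphi',$$
every point of $\varphi^{-1}(c)$ is critical for $E$. Apply Lemma 4.5 to $\varphi$ and $c$, and Lemma 4.4 to $E$. For large $y$ this gives
$$M_\varphi(y)\le C_0\big(\log M_E(y+3)+y+|\operatorname{Im}c|\big)\le C\log M_E(y+3). \tag{4.3}$$

Next, Lemma 4.4(a) for $\varphi$, Corollary 4.6(b) and (4.2) give, for large $y$,
$$\exp(\kappa M_E(y))\le M_\varphi(\kappa M_E(y))\le M_{\varphi\circ E}(y+1)\le\exp(CM_\varphi(y+1)).$$
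So $M_E(y)\le CM_\varphi(y+1)$, with a new constant $C$. Combining this with (4.3), and enlarging $C$ again, we get
$$M_\varphi(y)\le C\log M_\varphi(y+4).$$
Applying this inequality twice gives $M_\varphi(y)\le\log M_\varphi(y+8)$ for large $y$.

Let $k$ be as in Lemma 4.7. For large $y$ we now have
$$\exp^k(y+8k)\ge M_\varphi(y+8k)\ge\exp^k(M_\varphi(y))\ge\exp^k(e^{2y}).$$
This forces $y+8k\ge e^{2y}$ for all large $y$, which is false. ∎

*Proof of Proposition 4.3.* For a solution $(E,\varphi)$, let $L(\varphi)$ be the largest $j$ such that $\varphi$ is a composition of $j$ non-rotations in $\mathcal E$. Put $L(\varphi)=0$ if $\varphi$ is a rotation. This number is finite by Corollary 4.6(c) and Lemma 4.7.

We argue by induction on $L(\varphi)$. There is nothing to prove if $\varphi$ is a rotation, so suppose it is not.

Use (L) to lift $(E,\varphi):\mathcal C\to\mathcal C^2$ to a non-constant map $a:\mathcal C\to S$, where $S$ is a component of $\mathcal B$. By Liouville's theorem, $S$ is not hyperbolic. Lemma 4.2 identifies $S$ with $\mathcal C$. Writing $\iota|_S=(b,\psi)$, we obtain
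$$E=b\circ a,\qquad\varphi=\psi\circ a,\qquad a,b,\psi\in\mathcal E .$$

We claim that $a$ is not a rotation. For each $z$, the branch $a(z)$ is a branch at $(E(z),\varphi(z))$ of the analytic curve
$$\{(s,t)\in\mathcal C^2:\varphi(s)=f(t)\}.$$
This curve has finitely many branches at each point. If $a$ were injective, then $(E,\varphi)$ would have finite fibres, and $\varphi$ would be a rotation by Lemma 4.8. This proves the claim.

Put $E_1=a\circ b$. Then
$$\psi\circ E_1\circ a=\varphi\circ E=f\circ\psi\circ a,$$
so $(E_1,\psi)$ is a solution. By the claim, $L(\psi)<L(\varphi)$. The induction hypothesis gives $\psi=f^k\circ R$, with $k\ge0$ and $R$ a rotation. It follows that
$$a\circ b=E_1=R^{-1}\circ f\circ R$$
on $\mathbb T$, and hence on $\mathcal C$.

In particular, $M_{a\circ b}(y)=M_f(y)\le e^{Cy}$ for $y\ge1$. By Corollary 4.6(c), $a$ and $b$ cannot both be non-rotations. So $b$ is a rotation, and
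$$\varphi=\psi\circ a=f^k\circ R\circ R^{-1}\circ f\circ R\circ b^{-1}=f^{k+1}\circ(R\circ b^{-1}).$$
This completes the induction, and with it the proof of Theorem D. ∎
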